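# The triangulation complexity of Seifert fibred spaces and graph manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Jackson determined the triangulation complexity of Seifert fibred spaces with non-empty boundary, up to a non-explicit multiplicative constant. We determine it, up to explicit constants, for all orientable Seifert fibred spaces and all orientable irreducible graph manifolds, with or without boundary. This proves Jackson's conjecture for closed Seifert fibred spaces and answers her questions on graph manifolds and on explicit constants. The lower bounds come from Atiyah–Patodi–Singer ρ-invariants.

## 1. Introduction

All 3-manifolds are compact and oriented, and the letter $M$ denotes a connected one. A triangulation is a collection of tetrahedra with faces glued in pairs. The least number of tetrahedra in a triangulation of $M$ is $\Delta(M)$.

For coprime $0<q<p$, write $q/p=[0;a_1,\dots,a_m]$ with $a_m\ge2$, and put $\|q/p\|=\sum a_i$. For distinct slopes $a,b$ on a torus, let $\|a,b\|$ be the number of Farey triangles crossed by the geodesic from $a$ to $b$. It is standard that $\|\infty,q/p\|=\|q/p\|$, and that $\|a,b\|=0$ when $a$ and $b$ meet once. Since $\|a,b\|$ is symmetric and $GL_2(\mathbb Z)$-invariant, $\|q/p\|$ is unchanged when $q$ is replaced by $\pm q^{\pm1}\bmod p$.

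### Previous results

* Jackson [J] proved that a Seifert fibred space with non-empty boundary, other than the solid torus, has $\Delta$ comparable to $1+|\chi(\Sigma)|+\sum\|q_i/p_i\|$. Here $\Sigma$ is the base surface and $(p_i,q_i)$ are the singular fibres. The constant in her lower bound is not explicit. She also sketches partial lower bounds for closed Seifert spaces with a vertical essential torus and for graph manifolds. These do not detect Euler numbers or gluing maps.
* Lackenby and Purcell [LP] determined $\Delta$ for elliptic and Sol manifolds, again up to non-explicit constants.
* Exact values are known for special families. These include $L(2n,1)$ [JRT], $L(3n,1)$ [HS], and some $\widetilde{SL}_2(\mathbb R)$-manifolds [JRST].
* Good upper bounds for closed Seifert and graph manifolds are in [MP] and [CM].

To my knowledge, the closed case, the graph manifold case and the question of explicit constants, all posed in [J, §6], have remained open.

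### New results

Let $M$ be Seifert fibred over a surface $\Sigma$, orientable or not, with singular fibres $(p_i,q_i)$, where $0<q_i<p_i$. Let $e$ be the rational Euler number if $M$ is closed, and let $e=0$ otherwise. Put
$$\Phi(M)=1+|\chi(\Sigma)|+|e|+\sum_i\|q_i/p_i\|.$$

**Theorem A.** *Suppose the base orbifold is neither a disc with at most one cone point nor a sphere with at most two cone points. Then*
$$\frac{\Phi(M)}{202}-2\le\Delta(M)\le46\,\Phi(M).$$
*In particular $\Delta(M)\ge\Phi(M)/606$.*

The exclusions are necessary, since the solid torus and $S^3$ have fibrations with arbitrarily large $\Phi$. The other excluded manifolds are $S^2\times S^1$ and the lens spaces, which Theorem C treats. Using the integer Euler number instead of $e$ changes $\Phi$ by a factor of at most 2.

Theorem A includes the non-Haken Seifert spaces. For example, the complexity of the Brieskorn homology sphere $\Sigma(2,3,6k-1)$ grows linearly in $k$.

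Call $M$ a *non-geometric graph manifold* if it is irreducible, has empty or toroidal boundary, has only Seifert pieces in its JSJ decomposition, and is neither Seifert fibred nor Sol. We recall the standard structure of such a manifold.

* Each piece $M_v$ either has a base orbifold of negative Euler characteristic or is the twisted $I$-bundle $K$ over the Klein bottle. We fibre $K$ over the Möbius band.
* No two copies of $K$ are adjacent.
* On each JSJ torus $T$, the fibres $f_T,f'_T$ from the two sides have different slopes. This remains true if a copy of $K$ is given its other fibration.

If $M_v$ meets $\partial M$, put $e_v=0$. Otherwise fill each boundary torus of $M_v$ along the fibre from the other side, and let $e_v$ be the rational Euler number of the result. Put
$$\Phi(M)=\sum_v\Big(1+|\chi(\Sigma_v)|+|e_v|+\sum_i\|q_{vi}/p_{vi}\|\Big)+\sum_T\|f_T,f'_T\|.$$

**Theorem B.** *Every non-geometric graph manifold satisfies*
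$$\frac{\Phi(M)}{26000}\le\Delta(M)\le46\,\Phi(M).$$

For the remaining manifolds we make the estimates of [LP] explicit. A Sol manifold is either a torus bundle with Anosov monodromy or a union of two copies of $K$. In the second case, lifting each $K$ to $T^2\times I$ gives a double cover that is such a bundle. Let $\ell$ be the translation length of the monodromy on the tree dual to the Farey tessellation.

**Theorem C.** *Every lens space satisfies $\Delta(L(p,q))\ge(\|q/p\|-30)/20$. Every Sol manifold satisfies $\ell/40\le\Delta(M)\le\ell+16$.*

The value conjectured by Matveev and by Jaco and Rubinstein is $\Delta(L(p,q))=\|q/p\|-3$ for $p>3$.

### Method and credits

The proof has three parts.

1. Passing to a finite cover changes the ρ-invariant, divided by the degree, by at most $3(\Delta+1)$ times the rank (§3).
2. As the character varies, the ρ-invariants of a lens space detect the whole continued fraction sum (§4).
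3. Covers and $SO(3)$-representations let us vary these characters independently at all singular fibres and JSJ tori, so that their contributions cannot cancel (§§5–7).

The idea of bounding complexity by ρ-invariants, through counting 2-handles in a bordism, is due to Cha [Ch]. Lim [Li] refined it, using rational chains for finite groups. Both use $L^2$ ρ-invariants. The evaluation of sawtooth sums in §4 follows Ostrowski's classical method; see [BS] and [Pi] for closely related estimates. The covers in §7 are of the kind used in [LW] and [KL]. The rotation representations are as in [FS].

## 2. Facts about ρ-invariants

Let $E$ be a flat unitary bundle of rank $r$ over a closed, possibly disconnected, 3-manifold $Y$. The number $\rho(Y,E)\in\mathbb R$ of [APS] is a diffeomorphism invariant. It is additive under disjoint unions and direct sums, changes sign with the orientation, and vanishes for trivial $E$. If $(Y,E)$ bounds $(W,E)$, then by [APS, Theorem 2.4]
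$$\rho(Y,E)=r\operatorname{sign}(W)-\operatorname{sign}_E(W).$$

**Lemma 1.** *Let $W$ be an oriented bordism from $Y$ to $Y'$, built from $Y\times I$ by attaching handles, $h$ of which have index 2. If $E$ is a flat unitary bundle of rank $r$ over $W$, then*
$$|\rho(Y,E)-\rho(Y',E)|\le2hr.$$

*Proof.* The map $H_2(W;E)\to H_2(W,\partial W;E)$ factors through $H_2(W,Y;E)$, which has dimension at most $hr$. So $|\operatorname{sign}_E W|\le hr$. Likewise $|\operatorname{sign}W|\le h$. ∎

We use two standard computations.

**Lens spaces** [APS, Proposition 2.12]. Let $\zeta=e^{2\pi i/p}$. Let the generator $\gamma$ of $\pi_1L(p,q)$ act on $S^3$ by $(z,w)\mapsto(\zeta z,\zeta^qw)$, so that $\gamma$ is the core of one Heegaard solid torus. The character $\gamma\mapsto\zeta^k$ has ρ-invariant
$$R(k)=\pm\frac2p\sum_{j=1}^{p-1}\cot\frac{\pi j}{p}\cot\frac{\pi jq}{p}\sin^2\frac{\pi jk}{p},\tag{1}$$
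where the sign depends only on the orientation.

**Circle bundles.** Let $Y$ be a circle bundle of even Euler number $e$ over a closed orientable surface. Let $\lambda:\pi_1Y\to\{\pm1\}$ be non-trivial on the fibre. Then
$$\rho(Y,\lambda)=\pm(e/2-\operatorname{sgn}e),\tag{2}$$
where the sign depends only on conventions. Indeed, the double cover bounds the disc bundle of Euler number $e/2$, and the covering involution extends as fibrewise multiplication by $-1$. So (2) is the $G$-signature formula [CG, §2].

## 3. A transfer inequality

**Proposition 2.** *Let $M$ be closed and triangulated with $n$ tetrahedra. Let $\pi:\widetilde M\to M$ be a cover of degree $m$, and let $E$ be a flat unitary bundle of rank $r$ on $M$. Then*
$$\Big|\rho(M,E)-\frac1m\rho(\widetilde M,\pi^*E)\Big|\le3(n+1)r.$$
*In particular, $|\rho(M,E)|\le3(n+1)r$ if $E$ has finite holonomy. If $M$ is a rational homology sphere, 3 can be replaced by 2.*

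*Proof.* Take the handle decomposition with one $i$-handle for each $i$-simplex. There are $2n$ faces. Merge the 3-handles with the $n-1$ 2-handles corresponding to a spanning tree of the dual graph, obtaining one ball $B$.

Let $H$ be the union of the 0- and 1-handles. There remain $n+1$ 2-handles $h_F=D^2\times I$. Each meets $H$ in $\partial D^2\times I$ and meets $B$ in $D^2\times\partial I$. Each runs over the 1-handles along three strips in total, compatibly with the product structures.

Let $Z$ be the disjoint union of $m$ copies of $M$. We build a bordism starting from $Z\sqcup(-\widetilde M)$, together with a map to $M$ extending the projections. The bundle $E$ then pulls back to the bordism.

*Step 1.* Pair the $m$ lifts of $B$ in $Z$ with the $m$ lifts in $\widetilde M$. For each pair attach a 1-handle $B\times I$, mapped to $B$ by projection. The new boundary maps into $M\setminus\operatorname{int}B$.

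*Step 2.* In the new boundary, the preimage of $h_F$ consists of its $2m$ lifts, joined end to end by cylinders in the sides of the new 1-handles. So it has the form $D^2\times C_F$, where $C_F$ is a union of $k_F\le m$ circles. The map to $h_F$ is $\mathrm{id}\times u_F$ for some $u_F:C_F\to I$.

Extend $u_F$ over $k_F$ discs bounded by $C_F$, and attach the products of $D^2$ with these discs as 2-handles. After doing this for every $F$, the new boundary $Y'$ maps into $H$.

*Step 3.* Let $D_\varepsilon\times I$ be the 1-handle of $H$ belonging to an edge $\varepsilon$, with co-core disc $D_\varepsilon$. Its preimage in $Y'$ is $S_\varepsilon\times I$ for a closed orientable surface $S_\varepsilon$. This surface consists of:

* the $2m$ lifts of $D_\varepsilon$;
* $m$ bands from Step 1 for each arc of $\partial D_\varepsilon\cap B$, the number of such arcs being the number of strips on this handle;
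* $k_F$ discs from Step 2 for each strip that belongs to $h_F$.

Let $S_\varepsilon$ have $c_\varepsilon$ components and total genus $g_\varepsilon$. Computing its Euler characteristic gives
$$2g_\varepsilon=2c_\varepsilon-2m+\sum_{\text{strips on }\varepsilon}(m-k_F).$$
Every component contains a lift of $D_\varepsilon$ lying in $Z$, so $c_\varepsilon\le m$.

Choose a union of handlebodies $U_\varepsilon$ with boundary $S_\varepsilon$, and extend $S_\varepsilon\to D_\varepsilon$ over $U_\varepsilon$. Attach $U_\varepsilon\times I$ along $S_\varepsilon\times I$. This adds $g_\varepsilon$ 2-handles and some 3-handles.

The final boundary maps into the 0-handles of $M$, so the bundle on it is trivial. The total number $h$ of 2-handles satisfies
$$2h=2\sum_Fk_F+2\sum_\varepsilon g_\varepsilon=\sum_F(3m-k_F)-2\sum_\varepsilon(m-c_\varepsilon)\le3m(n+1).\tag{3}$$
Lemma 1 proves the first assertion. For the second, choose a cover that trivialises $E$.

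Finally, suppose $M$ is a rational homology sphere. Then $H_2(M\setminus\operatorname{int}B;\mathbb Q)=0$, so the boundaries of the $n+1$ faces $F$ are linearly independent. A non-zero maximal minor of the boundary matrix gives distinct edges $\varepsilon(F)$ such that $F$ runs over $\varepsilon(F)$.

Fix a strip of $h_F$ on $\varepsilon(F)$. Every lift of $D_{\varepsilon(F)}$ touches one of the $k_F$ discs belonging to this strip. Hence $c_{\varepsilon(F)}\le k_F$, and (3) gives $2h\le\sum_F(m+k_F)\le2m(n+1)$. ∎

## 4. Lens spaces

**Proposition 3.** *The function $R$ in (1) is even and satisfies $|R(k)-R(k-1)|\le2$. Moreover*
$$\max R-\min R\ge\tfrac15\|q/p\|-2.$$

*Proof.* We may take the plus sign in (1). Evenness is clear. Let $\alpha=\bar q/p\in(0,1)$, where $q\bar q\equiv1\pmod p$. Put $((x))=\{x\}-\frac12$ for $x\notin\mathbb Z$, and $((x))=0$ for $x\in\mathbb Z$. We use the identities
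$$\cot x\,\big(\sin^2kx-\sin^2(k-1)x\big)=\tfrac12\big(\sin2kx+\sin2(k-1)x\big),$$
$$((a/p))=-\frac1{2p}\sum_{j=1}^{p-1}\cot\frac{\pi j}p\,\sin\frac{2\pi ja}p.$$
They give $R(k)-R(k-1)=-2((k\alpha))-2(((k-1)\alpha))$. This proves the bound on differences, and also
$$R(N)=-4\sum_{j=1}^N((j\alpha))+2((N\alpha)).\tag{4}$$

*Notation.* Write $\alpha=[0;a_1,\dots,a_m]$ with $a_m\ge2$, so that $\sum a_i=\|q/p\|$. Define
$$u_0=0,\quad u_1=1,\quad u_{i+1}=a_iu_i+u_{i-1},$$
$$\eta_0=1,\quad\eta_1=\alpha,\quad\eta_{i+1}=\eta_{i-1}-a_i\eta_i.$$
The $\eta_i$ decrease to $\eta_{m+1}=0$, and $u_{i+1}\eta_i+u_i\eta_{i+1}=1$. Also $u_i\alpha=v_i+(-1)^{i-1}\eta_i$ for an integer $v_i$ coprime to $u_i$.

*Evaluating (4).* Fix $\sigma=\pm1$, and let $J$ be the set of $i\in\{1,\dots,m\}$ with $(-1)^{i-1}=\sigma$. For $i\in J$ choose $b_i\in\{\lfloor a_i/2\rfloor,\lceil a_i/2\rceil\}$. Put
$$N_i=\sum_{l\in J,\ l\le i}b_lu_l,\qquad N=\sum_{i\in J}b_iu_i,\qquad\theta=\sum_{i\in J}b_i\eta_i.$$
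Telescoping the recursions gives $N_i\eta_i\le u_{i+1}\eta_i\le1$ and $\theta\le\sum_{i\in J}a_i\eta_i\le1$. Equality throughout either chain would require $m\in J$ and $b_m=a_m$, which is impossible as $a_m\ge2$. So $N_i\eta_i<1$ and $0\le\theta<1$.

Hence, for $i\in J$ and $1\le j\le N_i$,
$$\sigma((j\alpha))=\frac{(\sigma jv_i\bmod u_i)+j\eta_i}{u_i}-\frac12.$$
The range $N_{i-2}<j\le N_i$ contains each residue modulo $u_i$ exactly $b_i$ times. The sum of $\sigma((j\alpha))$ over this range is therefore
$$-\tfrac12b_i+\tfrac12b_i\eta_i(N_i+N_{i-2}+1).$$
Also $\sigma((N\alpha))=((\theta))\ge\theta-\frac12$. Substituting in (4),
$$\sigma R(N)\ge\sum_{i\in J}2b_i\big(1-\eta_i(2N_{i-2}+b_iu_i)\big)-1.\tag{5}$$

*Averaging.* Choose the $b_i$ independently and uniformly from their allowed values. Let $\delta_i=1$ if $a_i$ is odd, and $\delta_i=0$ otherwise. Then
$$\mathbb Eb_i=a_i/2,\qquad\mathbb Eb_i^2=(a_i^2+\delta_i)/4,\qquad\mathbb EN_{i-2}\le u_{i-1}/2.$$
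Put $x_i=u_{i-1}/u_i$ and $y_i=\eta_{i+1}/\eta_i$. Both lie in $[0,1]$, and $1/(u_i\eta_i)=a_i+x_i+y_i$. So the $i$th summand of (5) has expectation at least
$$G_i=\frac{a_i^2-\delta_i+2a_iy_i}{2(a_i+x_i+y_i)}\ge0.$$
Using both values of $\sigma$ gives $\max R-\min R\ge\sum_{i=1}^mG_i-2$. Now:

* If $a_i\ge3$, then $G_i\ge(a_i-1)/2\ge(a_i+1)/5$.
* If $a_i=2$, then $G_i\ge2/3\ge(a_i+1)/5$.
* If $a_i=a_{i+1}=1$, then $y_i=1/(1+y_{i+1})\ge\frac12$, so $G_i\ge\frac15$.

Every other index with $a_i=1$ is followed by one with $a_{i+1}\ge2$, which has a surplus of $\frac15$. Thus $\sum G_i\ge\frac15\sum a_i$. ∎

**Corollary 4.** *There are integers $k^\pm\in[p/4,p/2]$ with*
$$R(2k^+)-R(2k^-)\ge\tfrac15\|q/p\|-6.$$

*Proof.* Since $R$ is even and $p$-periodic, it attains its extrema in $[p/2,p]$. Each integer in this interval is within 1 of an even integer in the interval. Moving to that even integer changes $R$ by at most 2. ∎

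**Proof of the lower bounds in Theorem C.** For a lens space with $n$ tetrahedra, Proposition 2 gives $|R|\le2(n+1)$. By Proposition 3,
$$\|q/p\|\le20n+30.\tag{6}$$

Now take a torus bundle with Anosov monodromy $A$ and $n$ tetrahedra. In its infinite cyclic cover, subdivide finitely many tetrahedra to make one fibre a subcomplex. Make the translated subdivision at the $k$th translate of that fibre. The region between the two fibres has $kn+O(1)$ tetrahedra as $k\to\infty$, and its boundary triangulations do not depend on $k$.

Fill its ends along a fixed slope $a$ and the translate of $a$. This gives a lens space with $kn+O(1)$ tetrahedra and meridians $a$ and $A^{\pm k}a$. The Farey triangles at $a$ have bounded projection to the axis of $A$, because the ends of the axis are irrational. So $\|a,A^{\pm k}a\|\ge k\ell-O(1)$, and (6) gives $\ell\le20n$.

For a union of two copies of $K$, apply this to the double cover. ∎

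## 5. Three lemmas on Seifert pieces

In this section $M$ is closed and is cut by a possibly empty family of disjoint tori into Seifert fibred pieces. We assume that the two fibres on each torus have different slopes. Let $t$, $w$ and $s$ be the numbers of tori, pieces and singular fibres.

For each torus $T$, write $\|T\|=\|f_T,f_T'\|$. Let $L_T$ be the lens space, possibly $S^3$, obtained from a collar of $T$ by filling each end along the fibre on that side.

For a singular fibre $c$ of type $(p,q)$, write $\|c\|=\|q/p\|$. Let $L_c$ be obtained from a fibred neighbourhood of $c$ by filling along the regular fibre. The core of the added solid torus generates $\pi_1L_c=\mathbb Z/p$ and corresponds to the loop around the cone point.

The continued fraction sums of $L_T$ and $L_c$ are $\|T\|$ and $\|c\|$.

**Lemma 5 (filling).** *Let $E$ be a flat unitary bundle of rank $r$ on $M$, with trivial holonomy along the regular fibres of all pieces. Then $E$ induces bundles on the $L_T$ and $L_c$, and*
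$$\Big|\rho(M,E)-\sum_T\rho(L_T,E)-\sum_c\rho(L_c,E)\Big|\le2wr.$$

*Proof.* Remove from each piece the collars of the tori and the neighbourhoods of the singular fibres. What remains is a circle bundle $X_v$ over a connected surface. Attach the associated disc bundle to $M\times I$ along $X_v\times\{1\}$. The bundle $E$ extends over it.

A $j$-handle of the surface gives a $(j+2)$-handle of the bordism. The surface has a handle decomposition with one 0-handle, so we add one 2-handle for each piece. The effect on the boundary is to delete $X_v$ and fill each exposed torus along the fibre. Apply Lemma 1. ∎

We may also perform this construction on only some of the pieces. Then only their fibres need have trivial holonomy.

**Lemma 6 (size).** *Let $M$ be a closed manifold as in Theorem A or B, with the decomposition used there, and let $n=\Delta(M)$. Let $s_v$ be the number of singular fibres of $M_v$, and put $P=\sum_v(s_v-\chi(\Sigma_v))$. Then*
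$$t\le2n,\qquad w\le2n+1,\qquad P\le2n+1,\qquad s\le2n+3.$$

*Proof.* This is immediate if $M$ is Seifert fibred with $P\le0$. Otherwise, puncture the bases at their cone points. Cut them into $P$ pairs of pants, with punctures allowed as cuffs, and some Möbius bands.

Take the vertical tori over the cutting curves, together with the JSJ tori. They cut $M$ into pieces with incompressible boundary, none of which is $T^2\times I$. So these tori are incompressible and pairwise non-parallel.

By Bachman's form of Kneser–Haken finiteness [Ba], a closed 3-manifold with $n$ tetrahedra contains at most $2n$ disjoint, pairwise non-parallel, two-sided essential closed surfaces. Hence $t\le2n$ and $w\le t+1\le2n+1$.

The adjacency graph of the pants is connected, so it has at least $P-1$ edges. This gives $P-1\le2n$ and $s\le3P-2(P-1)=P+2$. ∎

Let $V_j$ be the irreducible unitary representation of $SO(3)$ of dimension $2j+1$. A rotation through $\vartheta$ acts on it with eigenvalues $e^{il\vartheta}$, $-j\le l\le j$.

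**Lemma 7 (rotations).** *Let $O$ be the base orbifold of a piece. Suppose that $O$ has a handle or a crosscap, or has at least three cone points and boundary circles in total. Then there are homomorphisms $\alpha^\pm:\pi_1^{\rm orb}O\to SO(3)$ with the following properties.*

1. *Every boundary circle maps to a rotation through $4\pi/7$.*
2. *Put $d_j(c)=\rho(L_c,V_j\alpha^+)-\rho(L_c,V_j\alpha^-)$. Then every singular fibre $c$ of the piece satisfies*
$$d_2(c)-d_1(c)\ge2\big(\tfrac15\|c\|-6\big).$$

*Proof.* We first show that for $k\ge3$ and any $\tau_1,\dots,\tau_k\in[\frac14,\frac12]$, there are rotations through the angles $2\pi\tau_i$ whose product is 1.

For $k=3$, take unit quaternions with real parts $\cos\pi\tau_1$ and $\cos\pi\tau_2$. As their axes vary, the real part of their product takes every value between $\cos\pi(\tau_1+\tau_2)$ and $\cos\pi(\tau_1-\tau_2)$. This range includes $\cos\pi\tau_3$, since $|\tau_1-\tau_2|\le\tau_3\le\tau_1+\tau_2\le1$. For $k>3$, use induction, writing a rotation through $2\pi/3$ as a product of two rotations with the prescribed angles.

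If $O$ has a handle or a crosscap, arbitrary rotations can be prescribed at its cone points and boundary circles, because every rotation is both a commutator and a square. So in all cases we may prescribe any angles in $[\pi/2,\pi]$.

Prescribe $4\pi/7$ at the boundary circles. At a cone point of order $p$, prescribe $2\pi k^\pm/p$, with $k^\pm$ given by Corollary 4 for $L_c$. Comparing eigenvalues,
$$\rho(L_c,V_2\alpha^\pm)-\rho(L_c,V_1\alpha^\pm)=R(2k^\pm)+R(-2k^\pm)=2R(2k^\pm).$$
This gives property 2. ∎

## 6. The lower bound in Theorem A

We use the naturality of Euler numbers [NR, Theorem 1.2]: if a fibre-preserving map $Y\to Y_0$ of closed Seifert spaces has degree $a$ on the base and degree $b$ on the regular fibre, then $e(Y)=(a/b)\,e(Y_0)$.

Let $n=\Delta(M)$, and first suppose that $M$ is closed. Its base orbifold is good, so it has a finite cover by a closed orientable surface $F$ [Sc]. Let $D$ be the degree. Pulling back the fibration gives a $D$-fold cover $Y\to M$, where $Y$ is a circle bundle over $F$ with Euler number $De$.

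**Singular fibres.** Let $E=V_j\alpha^\pm$ be as in Lemma 7, and put $r=2j+1$. Lemma 5 applied to $Y$ gives $|\rho(Y,E)|\le2r$. Proposition 2 then gives $|\rho(M,E)|\le(3n+5)r$. Lemma 5 applied to $M$ gives
$$\Big|\sum_c\rho(L_c,E)\Big|\le(3n+7)r.$$
Thus $|\sum_cd_j(c)|\le2(2j+1)(3n+7)$. Taking $j=1,2$, Lemma 7 yields $\sum_c(\frac15\|c\|-6)\le8(3n+7)$. Since $s\le2n+3$,
$$\sum_c\|c\|\le180n+370.$$

**Euler number.** Suppose $F$ is a sphere. Then either $D|e|\le1$, or $Y=L(D|e|,1)$ and (6) gives $D|e|\le20Dn+30$.

Otherwise pull $Y$ back over a connected $N$-fold cover of $F$, with $N$ even. The result has even Euler number, so it has a character of order two that is non-trivial on the fibre. By (2) and Proposition 2,
$$\tfrac12ND|e|-1\le3(NDn+1).$$
Letting $N\to\infty$ gives $|e|\le6n$. In all cases $|e|\le20n+30$.

**Conclusion.** Lemma 6 gives $|\chi(\Sigma)|\le\max(2,P)\le2n+1$. Adding these estimates,
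$$\Phi(M)\le202n+402.$$

If $M$ has boundary, its double $DM$ is a closed Seifert space satisfying the hypothesis of Theorem A. We have $\Delta(DM)\le2n$ and $\Phi(DM)\ge2\Phi(M)-1$. So $\Phi(M)\le202n+202$. ∎

## 7. The lower bound in Theorem B

Until §7.5, assume that $M$ is closed and that every base orbifold $O_v$ has $\chi(O_v)<0$. Put $n=\Delta(M)$.

### 7.1 Covers

We use two systems of finite-index subgroups $\Lambda_T\subset H_1(T)$:
$$\text{type I: }\ \Lambda_T=7H_1(T),\qquad\qquad\text{type II: }\ \Lambda_T=\langle7f_T,7f_T'\rangle.$$

**Lemma 8.** *For either type there is a connected finite cover $M'\to M$ with the following properties. Every torus over $T$ is the cover corresponding to $\Lambda_T$. Every piece is a product $F\times S^1$, with $F$ orientable of positive genus, and its fibre covers the regular fibre below with degree 7.*

*Proof.* Suppose $O_v$ has $b$ boundary circles. Cap each with a disc containing a cone point of order 7. This adds $b/7$ to the Euler characteristic. The result is still negative, since $\chi(O_v)\le-\frac16$ if $b=1$, $\chi(O_v)\le-\frac12$ if $b=2$, and $\chi(O_v)\le2-b$ always.

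So the capped orbifold has a finite cover by a closed orientable surface of genus at least 2. Remove the preimages of the caps and pull back the fibration. We get a cover $F_0\times S^1\to M_v$ whose boundary tori $T_j$ correspond to the subgroups $\mathbb Zf+7H_1(T)$, where $f$ is the fibre. These subgroups contain $\Lambda_T$.

In each group $A_j=H_1(T_j)/\Lambda_T$, the fibre has order exactly 7. Let $A$ be the quotient of $\bigoplus A_j$ that identifies all these fibre classes. Each $A_j$ injects into $A$. Let $z\in A$ be the sum of the classes of the oriented boundary circles of $F_0$. Define a finite group $G$ on the set $A\times(\mathbb Z/|A|)^2$ by
$$(a,x,y)(a',x',y')=(a+a'+xy'z,\ x+x',\ y+y').$$
Then $A$ is central in $G$, and $-z$ is a commutator.

Map each $H_1(T_j)$ onto $A_j\subset G$. Map one pair of handle generators of $\pi_1F_0$ to elements with commutator $-z$, and the other handle generators to 1. This defines a homomorphism $\pi_1(F_0\times S^1)\to G$. Its kernel gives a cover of $M_v$ with the required properties.

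Take copies of these covers so that the total degree over every piece is the same. The two sides of each $T$ then have equally many boundary tori above them, all corresponding to $\Lambda_T$. Glue these in pairs and take a component. ∎

Write $D$ for the degree of $M'$, and $w'$ for its number of pieces.

* In type I, each $T$ has $D/49$ tori $T'$ above it, and $\|T'\|=\|T\|$.
* In type II, the two fibres on every $T'$ form a basis of $H_1(T')$, so $L_{T'}=S^3$.

In type II, a piece $M'_u$ of degree $D_u$ over $M_v$ has $e_u=(D_u/49)e_v$. To see this, extend the covering to a fibre-preserving map of the filled pieces, and apply naturality with base degree $D_u/7$ and fibre degree 7. Hence
$$\sum_u|e_u|=\frac D{49}\sum_v|e_v|.\tag{7}$$

For either type, choose in each piece of $M'$ a cooriented vertical torus that does not separate the piece. Let $M'_N\to M'$ be the $N$-fold cyclic cover dual to the union of these tori. Then:

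* $M'_N$ still has $w'$ pieces, and $\Delta(M'_N)\le NDn$;
* each decomposing torus of $M'$ has $N$ homeomorphic lifts;
* each $e_u$ is multiplied by $N$.

**Lemma 9.** *Suppose we are given homomorphisms $\lambda_{T'}:H_1(T')\to\mathbb Z/k$ on the decomposing tori of $M'$. Suppose that, for each piece, they agree on its fibre. If $k\mid N$, their lifts extend to a homomorphism $H_1(M'_N)\to\mathbb Z/k$.*

*Proof.* On a piece $F\times S^1$, the only further condition for extension is that the values on the oriented boundary circles of $F$ sum to zero. In $M'_N$ this sum is $N$ times the corresponding sum in $M'$, so it vanishes. The extensions over the pieces combine by Mayer–Vietoris. ∎

We regard such homomorphisms as unitary characters.

**Lemma 10.** *Let $E$ be a flat unitary bundle of rank $r$ on $M$. If the seventh power of every regular fibre has trivial holonomy, then $|\rho(M,E)|\le3(n+1)r$.*

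*Proof.* Use a type II cover. Lemma 5 gives $|\rho(M'_N,E)|\le2w'r$, a bound independent of $N$. Apply Proposition 2 to $M'_N\to M$ and let $N\to\infty$. ∎

### 7.2 Gluing maps

Use a type I cover, and choose any character $\lambda_{T'}$ of each $L_{T'}$. Viewed on $T'$, it has finite order and kills both fibres. By Lemma 9, these characters extend over $M'_N$ for all sufficiently divisible $N$. Lemma 5 and Proposition 2 give
$$N\Big|\sum_{T'}\rho(L_{T'},\lambda_{T'})\Big|\le3(NDn+1)+2w'.$$
Letting $N\to\infty$, the sum has absolute value at most $3Dn$.

Choose the characters first to maximise every term, then to minimise every term. Proposition 3, whose estimate also holds trivially for $S^3$, gives
$$\frac D{49}\sum_T\big(\tfrac15\|T\|-2\big)\le6Dn.$$
Since $t\le2n$,
$$\sum_T\|T\|\le1490n.\tag{8}$$

### 7.3 Euler numbers

Use a type II cover. We may assume its graph of pieces is bipartite. If it is not, pass to the double cover dual to the union of the decomposing tori, which is again of type II.

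Sort the pieces by colour and by the sign of $e_u$. This gives a set $U$ of pairwise non-adjacent pieces, whose Euler numbers have one sign, with
$$\sum_{u\in U}|e_u|\ge\tfrac14\sum_u|e_u|.$$

The two fibres form a basis on each torus. So for even $N$, Lemma 9 gives a character $\lambda:\pi_1M'_N\to\{\pm1\}$ that is non-trivial on the fibres of exactly the pieces over $U$.

Apply the construction of Lemma 5 to all the other pieces. The new boundary consists of 3-spheres and, for each $u\in U$, a circle bundle of Euler number $Ne_u$. By (2), Lemma 1 and Proposition 2,
$$\frac N2\sum_{u\in U}|e_u|\le3(NDn+1)+3w'.$$
Letting $N\to\infty$ and using (7),
$$\sum_v|e_v|\le49\cdot4\cdot6\,n=1176n.\tag{9}$$

### 7.4 Singular fibres

Choose $\alpha_v^\pm$ on every piece by Lemma 7, and fix $j\in\{1,2\}$. We complete the bundles $V_j\alpha_v^\pm$ to bundles on $M$.

*Construction of the bundles.* Let $Q$ be the push-forward to $M$ of the trivial line bundle on a type I cover, and put $d=D/49$. On each $T$, the bundle $Q$ is $d$ copies of the regular representation of $H_1(T)/7H_1(T)$.

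On $M_v$, split $Q=Q_v^0\oplus Q_v^1$, where $Q_v^0$ consists of the vectors fixed by the regular fibre $f$. This is a splitting of flat bundles because $\langle f\rangle$ is normal in $\pi_1M_v$. On a boundary torus, $Q_v^0$ is $d$ copies of the regular representation of
$$H_1(T)/(\mathbb Zf+7H_1(T))\cong\mathbb Z/7.$$

The weights of $V_j\oplus V_{6-j}$ cover every residue modulo 7 exactly twice. So on the group generated by a rotation through $4\pi/7$, this representation is twice the regular one. Define bundles on $M_v$ by
$$A_v^\pm=(V_j\alpha_v^\pm)^{\oplus d},\qquad C_v=(V_{6-j}\alpha_v^+)^{\oplus d}\oplus(Q_v^1)^{\oplus2}.$$
Then $A_v^\pm\oplus C_v$ is isomorphic to $Q^{\oplus2}$ on every boundary torus.

Glue the bundles $A_v^+\oplus C_v$ to obtain a flat unitary bundle $E^+$ on $M$, of rank $98d$. Choose isomorphisms $\phi_v:A_v^+\to A_v^-$ over $\partial M_v$, which exist by Lemma 7(1). Transport the gluing maps of $E^+$ by $\phi_v\oplus\mathrm{id}$, and use them to glue the bundles $A_v^-\oplus C_v$ to a bundle $E^-$. Lemma 10 applies to both bundles, so
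$$|\rho(M,E^+)-\rho(M,E^-)|\le6(n+1)\cdot98d.$$

*Comparison of the bundles.* Start with $(M,E^+)\sqcup(-M,E^-)$. For each $T$, attach $(T\times[-1,1])\times I$, joining the two collars of $T$. This uses two 2-handles for each torus. By the definition of $E^-$, the bundles extend over this bordism.

The new boundary is the union of the doubles $DM_v$. On $DM_v$ the bundle is the direct sum of $A_v^+\cup_{\phi_v}A_v^-$ and the double of $C_v$. The second summand has $\rho=0$, because it is invariant under the reflection of $DM_v$.

The first summand has trivial fibre holonomy. By Lemma 5 for the closed Seifert space $DM_v$, its ρ-invariant is within $2(2j+1)d$ of $d\sum_{c\subset M_v}d_j(c)$. Applying Lemma 1 and dividing by $d$,
$$\Big|\sum_cd_j(c)\Big|\le98\big(6(n+1)+4t\big)+2(2j+1)w.$$

Add these inequalities for $j=1,2$, and use Lemmas 6 and 7:
$$2\sum_c\big(\tfrac15\|c\|-6\big)\le196(14n+6)+16(2n+1)=2776n+1192.$$
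Since $s\le2n+3$,
$$\sum_c\|c\|\le7000n+3070.\tag{10}$$

For every piece, $s_v-\chi(\Sigma_v)\ge\max(1,|\chi(\Sigma_v)|)$. So Lemma 6 gives $\sum_v(1+|\chi(\Sigma_v)|)\le4n+2$. Together with (8), (9) and (10),
$$\Phi(M)\le9670n+3072\le12742\,\Delta(M).\tag{11}$$

### 7.5 Klein bottles and boundary

Suppose $M$ is closed and has $\kappa\ge1$ pieces equal to $K$. Let $\widehat M$ be the double cover dual to their Klein bottles. Every other piece lifts to two copies. Each $K$ lifts to $T^2\times I$, which we regard as the collar of a single JSJ torus. So (11) applies to $\widehat M$, and Lemma 6 gives $\kappa\le2\Delta(\widehat M)$.

On $\partial K$, give the fibre slope $\infty$ and the boundary of the Möbius section slope $0$. The neighbouring fibre has slope $x=q/p\ne0,\infty$. Then $K$ and its boundary torus contribute $1+|x|+\|\infty,x\|$ to $\Phi(M)$.

The covering involution acts on slopes by $x\mapsto-x$. The geodesic from $x$ to $-x$ crosses the Farey edge $(0,\infty)$. So the new torus contributes
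$$\|x,-x\|=2\big(\lfloor|x|\rfloor+\|\infty,x\|\big)$$
to $\Phi(\widehat M)$.

In each of the two copies of the neighbouring piece, a filling slope changes from $\infty$ to $-x$. Changing a filling slope from $a$ to $b$, in a piece with fibre $f$, changes the Euler number by $|a\cdot b|/(|a\cdot f|\,|b\cdot f|)$ in absolute value. Here this equals $1/(2|pq|)\le\frac12$.

Altogether $\Phi(\widehat M)\ge2\Phi(M)-5\kappa$. Therefore
$$2\Phi(M)\le12752\,\Delta(\widehat M)\le2\cdot12752\,\Delta(M).$$

Finally, suppose $M$ has boundary. Its double $DM$ is a closed non-geometric graph manifold. Every JSJ torus of $M$, and every piece disjoint from $\partial M$, appears twice in $DM$. Every other piece is doubled along its intersection with $\partial M$. Hence
$$\Phi(M)\le\Phi(DM)\le12752\,\Delta(DM)\le25504\,\Delta(M).\qquad∎$$

## 8. Upper bounds

This is the standard layering construction (compare [J], [MP], [CM]). We include it to fix the constant. One-vertex triangulations of a torus correspond to Farey triangles. Layering one tetrahedron on a boundary torus moves its triangulation to an adjacent triangle.

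Consider a piece with base $\Sigma$, with $s$ singular fibres, and with $t_v\le2+|\chi(\Sigma)|$ boundary components on JSJ tori. Remove neighbourhoods of the singular fibres and of one regular fibre. This leaves a circle bundle over a surface $S$ that has boundary and is not a disc. On each boundary torus, give the fibre slope $\infty$ and a section slope $0$.

Choose the section so that the meridians of the singular fibres, and the fibres of the adjacent pieces, have slopes in $[0,1)$. The meridian of the removed regular fibre then has an integer slope $b$ with
$$|b|\le|e_v|+s+t_v.$$
If the piece meets $\partial M$, we arrange $b=0$ by twisting the section there.

Triangulate $S$ with one vertex on each boundary circle and no other vertices. If $S$ has $\beta$ boundary circles, the number of triangles is
$$\beta-2\chi(S)\le2-3\chi(S)\le5+3s+3|\chi(\Sigma)|.$$
Cutting the circle bundle along the section gives one prism over each triangle. Choose diagonals in the square faces and cone each prism from its centre, using 8 tetrahedra. We choose the diagonals so that every boundary torus has the triangulation $(\infty,0,1)$.

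There is a three-tetrahedron solid torus whose one-vertex boundary triangulation has the meridian as an edge. It is obtained from the one-tetrahedron solid torus by two layerings, which change the intersection numbers of the edges with the meridian by $(1,2,3)\to(1,1,2)\to(0,1,1)$. So, by layering:

* refilling a singular fibre $c$ costs at most $\|c\|+2$ tetrahedra;
* refilling the regular fibre costs at most $|b|+3$;
* gluing across a JSJ torus $T$ costs at most $\|T\|+1$.

Apart from $\sum_T\|T\|$, the cost for each piece is therefore at most
$$43+27s+24|\chi(\Sigma)|+\tfrac32t_v+|e_v|+\sum_c\|c\|.$$
Since $\|c\|\ge2$ and $t_v\le2+|\chi(\Sigma)|$, this is at most $46\big(1+|\chi(\Sigma)|+|e_v|+\sum_c\|c\|\big)$. Thus $\Delta(M)\le46\,\Phi(M)$ in Theorems A and B.

For a Sol torus bundle, triangulate $T^2\times I$ by two coned prisms and layer $\ell$ tetrahedra along the axis of the monodromy.

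For a union of two copies of $K$, use one coned prism for each copy. The two covering involutions each invert the edge of the Farey tree dual to $(0,\infty)$ in their own coordinates. The monodromy is their product, so the midpoints of these edges are $\ell/2$ apart, and $\ell/2$ layers suffice.

In both cases $\Delta(M)\le\ell+16$. This completes the proofs of Theorems A, B and C. ∎
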